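\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\ve}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\Geo}{{\rm Geo}}
\newcommand{\Opt}{\mathrm{OptGeo}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\ee}{{\rm e}}
\newcommand{\sfd}{\mathsf d}
\newcommand{\M}{\mathsf M}

\begin{document}

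\title[Sharp inequalities for branching $\CD^*(K,N)$ spaces]
{Localization and sharp inequalities in branching metric measure spaces with lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a localization theorem for all metric measure spaces satisfying the reduced curvature-dimension condition $\CD^*(K,N)$, with $K\in\R$ and $N\in(1,\infty)$. No assumption is made on the branching of geodesics, and the needles are allowed to overlap.

As a consequence, the sharp Brunn-Minkowski, $p$-spectral gap, log-Sobolev, Talagrand, Sobolev and L\'evy-Gromov-Milman inequalities, obtained by Cavalletti and Mondino for essentially non-branching spaces, hold with the same constants on every $\CD^*(K,N)$ space.

We also show that the conditions $\CD^*(K,N)$, $\CD^e(K,N)$ and $\CD(K,N)$ are always equivalent. This was known for essentially non-branching spaces.
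\end{abstract}

\maketitle

\section{Introduction}

The curvature-dimension condition $\CD(K,N)$ of Lott-Villani \cite{LV1} and Sturm \cite{St} has a formally weaker version $\CD^*(K,N)$, due to Bacher-Sturm \cite{BS}. Cavalletti and Mondino \cite{CM1,CM2} proved that the main comparison inequalities of Riemannian geometry hold on $\CD^*(K,N)$ spaces with their sharp constants, provided the space is \emph{essentially non-branching}. Unlike the curvature-dimension conditions, this assumption is not stable under measured Gromov-Hausdorff convergence. It fails for $(\R^2,\|\cdot\|_\infty)$, and it fails for the $\CD(0,N)$ spaces of non-constant dimension constructed in \cite{Ma}. The purpose of this paper is to remove it.

\begin{remark}
Throughout, $K\in\R$ and $N\in(1,\infty)$. As in \cite{CM2}, a metric measure space $(X,\sfd,\mm)$ is proper and geodesic. The measure $\mm$ is Radon, has full support, and may be infinite.
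\end{remark}

\subsection{Localization}

A \emph{needle} is either a Dirac mass or a probability measure carried by one geodesic and having a one-dimensional $\CD(K,N)$ density; see Definition \ref{D:needle}. All our results rest on the following theorem.

\begin{theorem}[Localization, Theorem \ref{T:loc}]\label{T:introloc}
Let $(X,\sfd,\mm)$ satisfy $\CD^*(K,N)$, and let $f\in L^1(\mm)$ have bounded support and $\int f\,d\mm=0$. Then there are a $\sigma$-finite measure space $(Q,\qq)$ and a measurable family of needles $\{\mm_q\}_{q\in Q}$ such that
\begin{equation}\label{E:loc}
\mm=\int_Q\mm_q\,\qq(dq),\qquad \int f\,d\mm_q=0\quad\text{for $\qq$-a.e. }q\in Q .
\end{equation}
\end{theorem}

Localization originates in convex geometry; see Lov\'asz-Simonovits \cite{LS} and Fradelizi-Gu\'edon \cite{FG}. Klartag \cite{Kl} extended it to Riemannian manifolds by means of $L^1$ optimal transport, and Cavalletti-Mondino \cite{CM1} to essentially non-branching spaces. In these last two works the transport rays form a partition, and the needles are the conditional measures of $\mm$. In a branching space there is no such partition to start from. We do not claim that the needles in \eqref{E:loc} are disjoint, and none of the applications needs this.

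\subsection{Brunn-Minkowski inequality and the curvature-dimension condition}

The sharp Brunn-Minkowski inequality was presented in \cite{CM2} as a step towards the implication $\CD^*(K,N)\Rightarrow\CD(K,N)$. For essentially non-branching spaces this implication was later proved by Cavalletti-Milman \cite{CMi}, and by Li \cite{Li} when $\mm(X)=\infty$. Under the same assumption, Erbar-Kuwada-Sturm \cite{EKS} had shown that $\CD^*(K,N)$ is equivalent to their entropic condition $\CD^e(K,N)$. We prove these equivalences in general.

\begin{theorem}[Section \ref{S:CD}]\label{T:introCD}
For every metric measure space,
$$
\CD(K,N)\iff\CD^*(K,N)\iff\CD^e(K,N).
$$
Under any of these conditions, for all Borel sets $A_0,A_1$ of positive measure and all $t\in(0,1)$, the set $A_t$ of their $t$-intermediate points satisfies
\begin{equation}\label{E:BM}
\mm(A_t)^{1/N}\ge\tau^{(1-t)}_{K,N}(\theta)\,\mm(A_0)^{1/N}+\tau^{(t)}_{K,N}(\theta)\,\mm(A_1)^{1/N},
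\end{equation}
where $\theta$ is the infimum of $\sfd$ on $A_0\times A_1$ if $K\ge0$, and its supremum if $K<0$.
\end{theorem}

\begin{remark}
The local condition $\CD_{loc}(K,N)$ cannot be added to this list. Rajala \cite{R3} constructed a branching space which satisfies $\CD(0,4)$ locally, but no $\CD(K,N)$ condition globally.
\end{remark}

\subsection{Functional and isoperimetric inequalities}

Let $\lambda^{1,p}_{K,N,D}$, $\alpha^{LS}_{K,N,D}$, $\alpha^{p,r}_{K,N,D}$ and $\mathcal I_{K,N,D}(v)$ be the best constants for which (i), (ii), (iv) and (v) below hold on all one-dimensional $\CD(K,N)$ probability spaces contained in $[0,D]$. The first three are the model constants of \cite{CM2}. The last one is the model isoperimetric profile of E.~Milman \cite{Mi}, by \cite[Section 6]{CM1}. We write $|\nabla f|$ for the slope and $\mm^+$ for the outer Minkowski content.

\begin{theorem}[Sharp inequalities, Section \ref{S:ineq}]\label{T:introineq}
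Let $(X,\sfd,\mm)$ satisfy $\CD^*(K,N)$, with $\mm(X)=1$ and diameter at most $D<\infty$. Let $f$ be a Lipschitz function.
\begin{enumerate}
\item[(i)] If $p\in(1,\infty)$ and $\int f|f|^{p-2}d\mm=0$, then
$\lambda^{1,p}_{K,N,D}\int|f|^pd\mm\le\int|\nabla f|^pd\mm$.
\item[(ii)] If $f\ge0$ and $\int f\,d\mm=1$, then
$2\alpha^{LS}_{K,N,D}\int f\log f\,d\mm\le\int_{\{f>0\}}|\nabla f|^2/f\,d\mm$.
\item[(iii)] For every $\mu\in\cP(X)$ one has $\alpha^{LS}_{K,N,D}\,W_2^2(\mu,\mm)\le2\Ent(\mu)$.
\item[(iv)] If $p,r\in[1,\infty)$ and $p\neq r$, then
$$
\frac{\alpha^{p,r}_{K,N,D}}{p-r}\Big\{\Big(\int|f|^pd\mm\Big)^{r/p}-\int|f|^rd\mm\Big\}\le\int|\nabla f|^rd\mm .
$$
\item[(v)] Every Borel set $A$ satisfies $\mm^+(A)\ge\mathcal I_{K,N,D}(\mm(A))$.
\end{enumerate}
\end{theorem}

For $K>0$, (v) contains the L\'evy-Gromov inequality. In the same case (ii) and (iii) hold with $\alpha^{LS}=KN/(N-1)$, and (iv) holds with this constant when $N>2$, $r=2$ and $2<p\le2N/(N-2)$; see \cite[Sections 6 and 7]{CM2} for these one-dimensional values.

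Some sharp inequalities were already known on branching spaces, under the condition $\CD(K,N)$. They include \eqref{E:BM} \cite{St}, the Lichnerowicz bound \cite{LV2}, and the isoperimetric inequality of Balogh-Krist\'aly \cite{BK} for $\CD(0,N)$ spaces with Euclidean volume growth. To our knowledge, Theorem \ref{T:introineq} is new even for $\CD(K,N)$ spaces. For instance, Fathi-Violo \cite{FV} note that the sharp Sobolev inequality on $\CD(N-1,N)$ spaces was known only in the essentially non-branching case.

\subsection{Outline of the proofs}

Let $u$ be an $L^1$ Kantorovich potential for $f$. We cut $X$ into thin slabs between level sets of $u$. Section \ref{S:slab} proves a Brunn-Minkowski inequality with exponent $1/(N-1)$ for three equally spaced slabs. It applies to many bundles of rays at once, even if they compete for the same midpoints. The passage from $N$ to $N-1$ uses the dilation along rays of \cite{CS,CM1}.

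In Section \ref{S:loc} we discretize the slabs and share the volume of each cell among the paths through it. Each path demands the volume that would make its density concave. A fixed point argument, in the spirit of Wardrop equilibria for congested traffic, places a toll on the cells where demand exceeds supply. The paths which pay the full toll cannot avoid it, and Section \ref{S:slab} shows that such paths have enough room. So the excess demand vanishes in the limit, and the paths become needles.

Section \ref{S:CD} applies localization to the distance from each sublevel set of an $L^2$ Kantorovich potential. This strategy comes from \cite{Ca,CMi}. The function $\Phi$ used there and its properties, including the third order estimate \eqref{E:third}, are versions of results of \cite{CMi}; we include short proofs. The difference is that we construct a new optimal plan out of the needles, instead of analysing a given one.

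\section{Prerequisites}\label{S:pre}

We set $n:=N-1$. We write $\Geo(X)$ for the constant speed geodesics $\gamma:[0,1]\to X$, $\ell(\gamma)$ for the length, and $\ee_t(\gamma):=\gamma_t$. The set of $W_2$-optimal dynamical plans from $\mu_0$ to $\mu_1$ is $\Opt(\mu_0,\mu_1)$. It is convex and weakly compact. We use the same notation for finite measures of equal mass, and $\|\cdot\|$ is the total variation norm.

\subsection{Curvature-dimension conditions}

For $t\in[0,1]$ and $\theta\ge0$ let
$$
\sigma^{(t)}_{K,N}(\theta):=\frac{\sin(t\theta\sqrt{K/N})}{\sin(\theta\sqrt{K/N})},\qquad
\tau^{(t)}_{K,N}(\theta):=t^{1/N}\sigma^{(t)}_{K,n}(\theta)^{n/N}.
$$
The first quotient is read as $t$ if $K\theta^2=0$, as a quotient of hyperbolic sines if $K<0$, and as $+\infty$ if $K\theta^2\ge N\pi^2$. We agree that $0\cdot\infty=0$. By \cite[Part II, Lemma 1.2]{St},
\begin{equation}\label{E:coeff}
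\tau^{(t)}_{K,N}\ge\sigma^{(t)}_{K,N},\qquad t^{N'-N}\big(\tau^{(t)}_{K,N}\big)^N\ge\big(\tau^{(t)}_{K,N'}\big)^{N'}\quad\text{for }N'\ge N.
\end{equation}

\begin{definition}
The space satisfies $\CD(K,N)$ if for all $\mu_i=\varrho_i\mm\in\cP_2(X)$, $i=0,1$, there are an optimal coupling $\pi$ and a $W_2$-geodesic $\mu_t=\varrho_t\mm$ such that, for all $t$ and all $N'\ge N$,
$$
\int\varrho_t^{1-\frac1{N'}}d\mm\ge\int\Big[\tau^{(1-t)}_{K,N'}(\sfd(x,y))\varrho_0(x)^{-\frac1{N'}}+\tau^{(t)}_{K,N'}(\sfd(x,y))\varrho_1(y)^{-\frac1{N'}}\Big]d\pi .
$$
The condition $\CD^*(K,N)$ has $\sigma$ in place of $\tau$, and is required only for bounded supports. The condition $\CD^e(K,N)$ asks that any two measures in $\cP_2(X)$ with finite entropy $\Ent(\varrho\mm):=\int\varrho\log\varrho\,d\mm$ be joined by a geodesic with
$$
e^{-\Ent(\mu_t)/N}\ge\sigma^{(1-t)}_{K,N}(W)\,e^{-\Ent(\mu_0)/N}+\sigma^{(t)}_{K,N}(W)\,e^{-\Ent(\mu_1)/N},\qquad W:=W_2(\mu_0,\mu_1).
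$$
\end{definition}

By \eqref{E:coeff}, $\CD(K,N)$ implies $\CD^*(K,N)$. \emph{From now on $(X,\sfd,\mm)$ satisfies $\CD^*(K,N)$ or $\CD^e(K,N)$.}

\subsection{Needles and rays}

\begin{definition}\label{D:needle}
A probability measure on $X$ is a \emph{needle} if it is a Dirac mass, or if it is the image of $h\,dr$ under an isometric embedding of a compact interval, where $h\ge0$ is continuous and $(h^{1/n})''+\frac Kn h^{1/n}\le0$ in the sense of distributions.
\end{definition}

Such a density satisfies, for interior points $r_0<r_1$ and $t\in(0,1)$,
\begin{equation}\label{E:conc}
h((1-t)r_0+tr_1)^{1/n}\ge\sigma^{(1-t)}_{K,n}(r_1-r_0)\,h(r_0)^{1/n}+\sigma^{(t)}_{K,n}(r_1-r_0)\,h(r_1)^{1/n}.
\end{equation}

A $1$-Lipschitz function $w$ defines a closed partial order: $x\preceq_w y$ if $w(y)-w(x)=\sfd(x,y)$. A geodesic joining two such points is a \emph{$w$-ray}. For finite measures we write $\mu\preceq_w\mu'$ if they have an \emph{ordered coupling}, that is, one concentrated on $\{x\preceq_wy\}$. This relation is transitive by gluing, and it is closed under weak convergence. If $\mu\preceq_w\mu'$ live on $\{w\le R\}$ and $\{w\ge R\}$ respectively, a measurable choice of geodesics gives a measure $\lambda$ on $\{w=R\}$ with $\mu\preceq_w\lambda\preceq_w\mu'$. We omit the subscript when $w$ is clear.

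\subsection{Two volume estimates}

\begin{lemma}\label{L:supp}
Let $\mu_0,\mu_1\in\cP(X)$ have bounded supports, let $a_i\mu_i\le\mm$ with $a_i\ge0$, and let $t\in(0,1)$. Assume that every optimal coupling is concentrated on $\{\sfd\in\Theta\}$, where $\Theta$ is a compact interval. Then there is $\nu\in\Opt(\mu_0,\mu_1)$ such that the density $\varrho$ of the absolutely continuous part of $(\ee_t)_\sharp\nu$ satisfies
$$
\mm(\{\varrho>0\})^{1/N}\ge\inf_{\theta\in\Theta}\Big[\sigma^{(1-t)}_{K,N}(\theta)a_0^{1/N}+\sigma^{(t)}_{K,N}(\theta)a_1^{1/N}\Big].
$$
\end{lemma}

\begin{proof}
For a probability measure $\mu=\varrho\mm+\mu^{\rm sing}$ put $H(\mu):=\int\varrho^{1-1/N}d\mm$. The inequalities of Jensen and H\"older give $e^{-\Ent(\mu)/N}\le H(\mu)\le\mm(\{\varrho>0\})^{1/N}$. If $a_0,a_1>0$, either curvature condition gives the required lower bound for $H(\mu_t)$. If $a_i=0$, approximate $\mu_i$ weakly by measures with bounded densities and uniformly bounded supports, and drop the corresponding term in the curvature condition. The resulting inequality passes to the limit, because optimality is stable, $\sigma$ is lower semicontinuous, and $H$ is weakly upper semicontinuous on the probability measures of a compact set.
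\end{proof}

Put $\Lambda(t):=\sigma^{(1-t)}_{-|K|,N}(1)^{-N}$. This function is continuous and increasing on $[0,1)$, and $\Lambda(0)=1$. The next lemma and its proof are due to Rajala \cite{R1,R2}; we repeat the argument in the form needed here.

\begin{lemma}\label{L:rajala}
Let $\mu_0\le C\mm$ and $\mu_1$ have equal mass and bounded supports, and assume that every optimal coupling is concentrated on $\{\sfd\le1\}$. For each $t\in(0,1)$ there is $\nu\in\Opt(\mu_0,\mu_1)$ with $(\ee_t)_\sharp\nu\le C\Lambda(t)\mm$.
\end{lemma}

\begin{proof}
Let $C':=C\Lambda(t)$. The excess $\|((\ee_t)_\sharp\nu-C'\mm)_+\|$ is convex and lower semicontinuous in $\nu$. Suppose that its minimum is positive. For a minimizer write $(\ee_t)_\sharp\nu=\varrho\mm+\mu^{\rm sing}$ and $\Omega:=\{\varrho>C'\}$. A countable convex combination of minimizers is a minimizer. By equality in the convexity inequality, its set $\Omega$ is the union of the individual ones. So we can choose $\nu$ with $\mm(\Omega)$ maximal.

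Let $\nu'$ be the part of $\nu$ which at time $t$ lies in $\{\varrho>C'+\kappa\}$ or in a null set carrying $\mu^{\rm sing}$. For small $\kappa>0$ its mass $P$ exceeds $C'\mm(\Omega)$. Any optimal plan with the marginals of $\nu'$ can replace $\nu'$ inside $\nu$, so its geodesics have length at most $1$. Lemma \ref{L:supp} gives such a plan $\nu''$ whose density $\varrho''$ at time $t$ satisfies $\mm(\{\varrho''>0\})\ge P/C'>\mm(\Omega)$.

For small $\ve$, subtracting $\ve\nu'$ from $\nu$ lowers the excess by $\ve P$ and keeps the density above $C'$ on $\Omega$. Adding $\ve\nu''$ raises the excess by at most $\ve P$. By minimality equality holds, so $\varrho''=0$ a.e.\ on $\{\varrho<C'\}$. Thus $\nu+\ve(\nu''-\nu')$ is a minimizer with density above $C'$ on $\{\varrho''>0\}$. This contradicts the choice of $\nu$.
\end{proof}

\subsection{The case $N<2$}\label{Ss:low}

In this range the non-branching assumption holds automatically. Apply Lemma \ref{L:supp} to the uniform measure on $B_1(x)$ and to $\delta_x$. This gives $\mm(\bar B_r(x))\ge c_{K,N}\,r^N\mm(B_1(x))$ for $r<1$, so $X$ has Hausdorff dimension at most $N$.

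By Eriksson-Bique and Soultanis \cite{ES}, a space of finite Hausdorff dimension is covered, up to a null set, by charts whose dimension is at most the Hausdorff dimension. On each chart, the minimal weak upper gradient of a Sobolev function is a pointwise norm of a differential which depends linearly on the function. If $N<2$ the charts have dimension at most one, so $W^{1,2}(X)$ is a Hilbert space. Then $X$ is an $\RCD^*(K,N)$ space \cite[Theorem 3.17]{EKS}, and it is essentially non-branching \cite{RS}.

For $N<2$, Theorem \ref{T:introloc} therefore follows from the localization theorem of \cite{CM1}, extended to infinite measures in \cite{CM3}. One restricts each ray to a compact segment containing its intersection with $\supp f$, and writes the rest of $\mm$ as an integral of Dirac masses. \emph{In Sections \ref{S:slab} and \ref{S:loc} we assume $N\ge2$, that is $n\ge1$.}

\section{A Brunn-Minkowski inequality for thin slabs}\label{S:slab}

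In this section $w$ is any $1$-Lipschitz function and $\preceq$ stands for $\preceq_w$.

\subsection{Short shifts along rays}

\begin{lemma}\label{L:shift}
Let $I$ and $I'=[\inf I',\sup I')$ be intervals of positive length with $\sup I\le\inf I'<R\le\inf I+1$. Let $\mu\le C\mm$ have bounded support and live on $\{w\in I\}$. Let $\mu\preceq\lambda$, where $\lambda$ lives on $\{w=R\}$. Then there is a measure $\mu'$ on $\{w\in I'\}$ with $\mu\preceq\mu'\preceq\lambda$ and
$$
\mu'\le C\Lambda(t_0)\Big(\frac{|I|}{|I'|}+1\Big)\mm,\qquad t_0:=\frac{\inf I'-\inf I}{R-\inf I}.
$$
\end{lemma}

\begin{proof}
Cut $I$ into at most $|I|/|I'|+1$ intervals shorter than $I'$, and split an ordered coupling of $\mu$ and $\lambda$ accordingly. Consider one piece, and let $r$ be the left endpoint of its interval. If $w(y)=R$ then $\sfd(x,y)\ge R-w(x)$, with equality exactly when $x\preceq y$. Hence the optimal couplings between the marginals of this piece are the ordered ones. Apply Lemma \ref{L:rajala} at the time $t\le t_0$ given by $(1-t)r+tR=\inf I'$. Then $w(\gamma_t)=(1-t)w(\gamma_0)+tR\in I'$. It remains to sum over the pieces.
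\end{proof}

Applied to $-w$, the lemma moves measures backwards.

\subsection{The midpoint inequality}

For small $\delta>0$ and $a,c\ge0$ set
\begin{equation}\label{E:M}
\M(a,c):=b\Big(\frac{a^p+c^p}2\Big)^{1/p},\qquad p:=\frac1{n+\delta}\in(0,1),\quad b:=1+\frac{K\delta^2}2-\delta^3 .
\end{equation}

\begin{proposition}\label{P:slab}
For every small $\delta>0$ there is an integer $J\ge1/\delta$, depending only on $\delta,K,N$, with the following property. Put $\omega:=\delta/(2J)$ and $\omega_\pm:=(1\pm1/J)\omega$. Let $A\subset\{|w+\delta|\le\omega_+\}$ and $B\subset\{|w-\delta|\le\omega_+\}$ be compact. Let $\pi$ be a measure on $\{(x,y,s)\in A\times B\times[0,1]:x\preceq y\}$ with
\begin{equation}\label{E:adm}
x_\sharp\big((1-s)\pi\big)\le\mm,\qquad y_\sharp(s\pi)\le\mm .
\end{equation}
Then $\int\M(1-s,s)\,d\pi\le\mm(S)$, where
$$
S:=\{z:\ |w(z)|\le\omega_-,\ \ x\preceq z\preceq y\text{ for some }x\in A,\ y\in B\}.
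$$
\end{proposition}

We think of $(x,y,s)$ as a pair which uses the volume $1-s$ at $x$ and the volume $s$ at $y$. Since $\M$ is homogeneous, a pair using arbitrary volumes $(a,c)$ is represented by the point $(x,y,\frac c{a+c})$ with weight $a+c$.

\begin{proof}
{\bf Step 1: one bundle.} We choose $J$ so that the following holds. If $\mu_0\preceq\mu_1$ are probability measures on $A$ and $B$, with $a\mu_0\le\mm$, $c\mu_1\le\mm$, $a,c\ge0$ and $a+c>0$, then there is a measure $\mu$ on $S$ with $\mu_0\preceq\mu\preceq\mu_1$ whose absolutely continuous part has positive density on a set of measure at least $\M(a,c)$.

Choose $\lambda$ on $\{w=0\}$ with $\mu_0\preceq\lambda\preceq\mu_1$. For $r\in[-1,1]$ put
\begin{gather*}
l_0:=\frac{2a^{1/n}}{a^{1/n}+c^{1/n}},\qquad l_1:=2-l_0,\\
L_0(r):=-\delta+4\omega+l_0\omega_-r,\qquad L_1(r):=\delta-4\omega+l_1\omega_-r .
\end{gather*}
Divide $[-1,1]$ into $k$ equal intervals. For each of them, say $I$, use Lemma \ref{L:shift} to move the whole of $\mu_0$ towards $\lambda$ into $\{w\in L_0(I)\}$, and the whole of $\mu_1$ towards $\lambda$ into $\{w\in L_1(I)\}$. The target intervals are taken half-open, hence disjoint. If $l_i=0$, simply move $\mu_i$ to the constant level $L_i$. The two new measures have an ordered coupling, since $\lambda$ lies between them.

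Average over the $k$ intervals and let $k\to\infty$ along a subsequence. We obtain probability measures $\mu_0\preceq\mu_0'\preceq\mu_1'\preceq\mu_1$ with
$$
al_0\,\mu_0'\le C_J\mm,\qquad cl_1\,\mu_1'\le C_J\mm,\qquad C_J:=\Lambda(4/J)\,\omega_+/\omega_- .
$$
We also obtain an ordered coupling of $\mu_0'$ and $\mu_1'$ under which $(w(x),w(y))$ has the law of $(L_0(r),L_1(r))$, with $r$ uniform on $[-1,1]$.

This law is the monotone coupling on $\R$, which is the unique optimal one. Every coupling of $\mu_0'$ and $\mu_1'$ satisfies
$$
\int\sfd(x,y)^2\ge\int(w(y)-w(x))^2\ge W_2^2(w_\sharp\mu_0',w_\sharp\mu_1'),
$$
and ours gives equality. So every optimal coupling is ordered and projects to the same law. Its geodesics have length in $\Theta:=[2\delta-10\omega,2\delta]$ and midpoints in $\{|w|\le\omega_-\}$. Lemma \ref{L:supp} gives a midpoint measure $\mu$ whose density is positive on a set of measure at least
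$$
\frac{\min_\Theta\big(\sigma^{(1/2)}_{K,N}\big)^N}{C_J}\Big((al_0)^{\frac1N}+(cl_1)^{\frac1N}\Big)^N
=\frac{\min_\Theta\big(2\sigma^{(1/2)}_{K,N}\big)^N}{C_J}\Big(\frac{a^{1/n}+c^{1/n}}2\Big)^n .
$$
As $J\to\infty$, the first factor on the right tends to $(2\sigma^{(1/2)}_{K,N}(2\delta))^N=1+K\delta^2/2+O(\delta^4)$, which exceeds $b$ for small $\delta$. Since $p<1/n$ and power means increase with the exponent, every large $J$ has the required property.

\medskip
{\bf Step 2: sorting by the ratio of volumes.} The measures $\pi$ in the statement form a weakly compact set. So we may assume that $\pi$ maximizes $\int\M(1-s,s)\,d\pi$. Partition $[0,1]$ into $k\ge2$ intervals $E$ of equal length, and let $\pi_E$ be the restriction of $\pi$ to $\{s\in E\}$. If $\pi_E\ne0$, apply Step 1 to its normalized marginals, with
$$
a=\|\pi_E\|(1-\sup E),\qquad c=\|\pi_E\|\inf E .
$$
Call the resulting measure $\mu_E$. If the measures $\mu_E$ are mutually singular, then
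$$
\mm(S)\ge\sum_E\|\pi_E\|\,\M(1-\sup E,\inf E),
$$
and the proposition follows by letting $k\to\infty$.

\medskip
{\bf Step 3: the measures $\mu_E$ are mutually singular.} Suppose that $\mu_E\wedge\mu_{E'}\ne0$, with $E$ to the left of $E'$. Gluing along this common part gives a non-zero measure $\Xi$ on couples $((x,y,s),(x',y',s'))$. Its marginals are bounded by $\pi_E$ and $\pi_{E'}$, and $\Xi$-a.e.\ we have $x\preceq y'$ and $s<s'$. For $\bar s\in(s,s')$ and small $\ve>0$, replace these two pairs by the following three:
\begin{align*}
(x,y)&\quad\text{with volumes }\ (1-s-\ve(1-\bar s),\ s),\\
(x',y')&\quad\text{with volumes }\ (1-s',\ s'-\ve\bar s),\\
(x,y')&\quad\text{with volumes }\ (\ve(1-\bar s),\ \ve\bar s).
\end{align*}
The volume used at each point does not change. Since $p<1$, the function $\M_a(s):=\partial_a\M(1-s,s)$ is strictly increasing on $[0,1)$, and $\M_c(s):=\partial_c\M(1-s,s)$ is strictly decreasing on $(0,1]$. By Euler's identity, the derivative at $\ve=0$ of the sum of the three values of $\M$ is
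$$
(1-\bar s)\big(\M_a(\bar s)-\M_a(s)\big)+\bar s\big(\M_c(\bar s)-\M_c(s')\big)>0 .
$$
Hence some fixed rational $\bar s$ and $\ve$ give a strict gain on a set of positive $\Xi$-measure. Making the replacement on that set preserves \eqref{E:adm} and contradicts the maximality of $\pi$.
\end{proof}

\section{Localization}\label{S:loc}

\begin{theorem}\label{T:loc}
Let $N\ge2$ and let $f\in L^1(\mm)$ have bounded support. Let $u$ be a $1$-Lipschitz function with compact sublevel sets such that $f_-\mm\preceq_uf_+\mm$. Then \eqref{E:loc} holds with $Q\subset\cP(X)$, and with needles carried by $u$-rays.
\end{theorem}

Such a $u$ exists whenever $\int f\,d\mm=0$ and $f\ne0$. Indeed, take a Kantorovich-Rubinstein potential $u_0$ on $\supp f$ and set $u:=\min_{x\in\supp f}[u_0(x)+\sfd(x,\cdot)]$. So Theorem \ref{T:loc} and Section \ref{Ss:low} imply Theorem \ref{T:introloc}.

We may assume $f\ne0$. In this section $\preceq$ stands for $\preceq_u$, and
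$$
U:=\max_{\supp f}u,\qquad \gap(x,y):=\sfd(x,y)-u(y)+u(x)\ge0 .
$$
Given a small $\delta$, take $\M,J,\omega$ as in Proposition \ref{P:slab}. For $i\in\mathbb Z$ and $0\le j<J$ let
$$
r_i^j:=i\delta+2j\omega,\qquad X_i^j:=\{r_i^j-\omega\le u<r_i^j+\omega\}.
$$
We keep only the slabs $X_i^j$ which meet $\{u\le U\}$, and set $X^j:=\bigcup_iX_i^j$. The sets $X^j$ partition a set $Y_\delta$ with $\{u\le U\}\subset Y_\delta\subset\{u\le U+\delta\}$. Each $X^j$ will be treated separately.

\subsection{The transport problem on the slabs}

\begin{lemma}\label{L:leak}
There are finite measures $\pi^j$, concentrated on pairs $x\preceq y$ lying in different slabs of $X^j$, whose marginals $\pi^j_0,\pi^j_1$ satisfy
$$
\lim_{\delta\to0}\ \sum_j\big\|f\mm|_{X^j}-(\pi_1^j-\pi_0^j)\big\|=0 .
$$
\end{lemma}

\begin{proof}
Fix $\ve>0$ and an ordered coupling of $f_-\mm$ and $f_+\mm$. It does not charge the diagonal. After discarding mass at most $\ve$, we may assume that it lives on $\{\sfd\ge3l\}$ for some $l\in(0,1/2)$. We may also assume that its first marginal lives on finitely many disjoint compact sets $A_k\subset\supp f$ on which $f_-\le c_k\le f_-+\ve$, with constants $c_k$, and likewise for the second marginal. Join the pairs by geodesics.

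Let $\delta<l/4$ and fix $j$. Split the first marginal according to $k$, and to the index $i$ for which $u\in I:=[r_i^j-\omega-\delta,r_i^j-\omega)$. Apply Lemma \ref{L:shift} to each piece, with $I'=[r_i^j-\omega,r_i^j+\omega)$ and $R=r_i^j+l$. As $\lambda$ take the distribution of the points at level $R$ on the geodesics of that piece. The piece is moved by at most $2\delta$ into $X_i^j$, and its new density is at most $c_k\Lambda(\delta/l)(J+1)$.

Move the second marginal backwards in the same way. On each geodesic the level used for the first marginal precedes the level used for the second. So the two new measures have an ordered coupling. Let $\pi^j$ be this coupling divided by $J$.

The measure $\sum_j\pi_0^j$ has mass at least $\int f_-d\mm-\ve$. Since the slabs are disjoint,
$$
\sum_j\pi_0^j\le(1+1/J)\,\Lambda(\delta/l)\sum_kc_k\,\mm|_{\{\sfd(\cdot,A_k)\le2\delta\}} .
$$
As $\delta\to0$, the right side converges in norm to a measure bounded by $(f_-+\ve)\mm|_{\supp f}$. Hence $\limsup_{\delta\to0}\|\sum_j\pi_0^j-f_-\mm\|\le\ve+2\ve\,\mm(\supp f)$. The same holds for the second marginals. A diagonal choice of $\ve$ concludes the proof.
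\end{proof}

\subsection{A finite equilibrium}

Fix $\delta$ and $j$. Relabel the slabs of $X^j$ as $X_0,\dots,X_L$, with central levels $r_0,\dots,r_L$. Fix a continuous function $g$ with $\int_{Y_\delta}|f-g|\,d\mm\le\delta$, the same for all $j$. Fix also
$$
\kappa:=\omega/(4J),\qquad \ve\in(0,\kappa],\qquad \eta>0 .
$$
Partition each $X_i$ into finitely many Borel cells of diameter at most $\eta$, and choose a point in each cell, called a \emph{node}. Let $V_i$ be the set of nodes in $X_i$, and let $m(z)$ be the measure of the cell of $z$. A \emph{path} is an element $\gamma$ of $V_0\times\dots\times V_L$.

A \emph{configuration} $\xi$ assigns three kinds of non-negative numbers to every path $\gamma$: volumes $h_i^\gamma$ and leaks $E_i^{\gamma,\pm}$ at the nodes $\gamma_i$, and fluxes $F_i^\gamma$ on the edges $(\gamma_{i-1},\gamma_i)$. We set $F_0^\gamma=F_{L+1}^\gamma=0$ and require
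\begin{equation}\label{E:config}
F_{i+1}^\gamma=F_i^\gamma-g(\gamma_i)h_i^\gamma+E_i^{\gamma,+}-E_i^{\gamma,-},\qquad
\sum_{\gamma:\,\gamma_i=z}h_i^\gamma=m(z)\quad\text{for }z\in V_i .
\end{equation}
Let $E(\xi)$ be the sum of all leaks. A \emph{toll} is a function $T$ from the nodes to $[0,1]$. The corresponding cost is
$$
\mathcal C_T(\xi):=\sum_\gamma\sum_{i=1}^LF_i^\gamma\big[\gap(\gamma_{i-1},\gamma_i)+\ve T(\gamma_i)\big]+\kappa E(\xi).
$$
The \emph{demands} are $D_0^\gamma=D_L^\gamma=0$ and, for $0<i<L$,
$$
D_i^\gamma:=\min\big\{\M(h_{i-1}^\gamma,h_{i+1}^\gamma),\ F_i^\gamma/\eta,\ F_{i+1}^\gamma/\eta\big\}.
$$
For $z\in V_i$ put $D(z):=\sum_{\gamma:\,\gamma_i=z}D_i^\gamma$.

\begin{lemma}\label{L:equil}
There are a configuration $\xi$ and a toll $T$ such that:
\begin{enumerate}
\item[(a)] $\xi$ minimizes $\mathcal C_T$;
\item[(b)] $T(z)=1$ if $D(z)>m(z)$, and $T(z)=0$ if $D(z)<m(z)$;
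\item[(c)] for each $z\in V_i$, the numbers $D_i^\gamma-h_i^\gamma$ with $\gamma_i=z$ are all $\ge0$ or all $\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a configuration without flux and with total leak $E_0:=\sum_z|g(z)|m(z)$. So in (a) it suffices to minimize over the compact convex set of configurations with $E(\xi)\le E_0$. Fix $\zeta>0$. By Kakutani's theorem there is a pair $(\xi,T)$ such that $T$ maximizes $T'\mapsto\sum_zT'(z)(D(z)-m(z))$ and $\xi$ minimizes, over this set, the linear functional
\begin{equation}\label{E:VI}
\xi'\mapsto\mathcal C_T(\xi')-\zeta\sum_{\gamma,i}\phi_i^\gamma\,h_i^\gamma(\xi'),\qquad \phi_i^\gamma:=(D_i^\gamma-h_i^\gamma)_+ .
\end{equation}
Here the demands and the weights $\phi$ are those of $\xi$. Then (b) holds. We show that (c) holds too. Both conditions are closed, so the lemma will follow by letting $\zeta\to0$.

Suppose that two paths $\gamma,\gamma'$ pass through $z\in V_i$, with $D_i^\gamma>h_i^\gamma$ and $D_i^{\gamma'}<h_i^{\gamma'}$. Then $\phi_i^\gamma$, $F_i^\gamma$, $F_{i+1}^\gamma$ and $h_i^{\gamma'}$ are positive, and $\phi_i^{\gamma'}=0$. If $g(z)=0$, moving some volume at $z$ from $\gamma'$ to $\gamma$ lowers \eqref{E:VI}, which is impossible.

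Let $g(z)>0$. Let $k>i$ be the smallest index with $F_{k+1}^\gamma=0$. By \eqref{E:config}, one of the terms $g(\gamma_k)h_k^\gamma$ and $E_k^{\gamma,-}$ is positive; call it the sink. Let $k'\le i$ be the largest index with $F_{k'}^{\gamma'}=0$. One of the terms $-g(\gamma'_{k'})h_{k'}^{\gamma'}$ and $E_{k'}^{\gamma',+}$ is positive; call it the source. This follows from $F_{k'+1}^{\gamma'}>0$ if $k'<i$, and from $g(z)h_i^{\gamma'}>0$ if $k'=i$. For a small $t>0$ make three changes.
\begin{itemize}
\item On $\gamma$, lower the sink and the fluxes $F_{i+1},\dots,F_k$ by $t$, and raise $h_i$ by $t/g(z)$.
\item On $\gamma'$, lower the source and the fluxes $F_{k'+1},\dots,F_i$ by $t$, and lower $h_i$ by $t/g(z)$.
\item On the path $(\gamma'_0,\dots,\gamma'_i,\gamma_{i+1},\dots,\gamma_L)$, raise the same source, the same sink and the fluxes $F_{k'+1},\dots,F_k$ by $t$.
\end{itemize}
The result satisfies \eqref{E:config}. It has the same total leak and the same total flux on each edge, hence the same cost. Volumes have been lowered at most at $(\gamma,k)$, $(\gamma',k')$ and $(\gamma',i)$. The weight $\phi$ vanishes at all three places, at the first two because an adjacent flux is zero. Since $\phi_i^\gamma>0$, the value of \eqref{E:VI} has decreased, a contradiction.

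The case $g(z)<0$ is symmetric: reverse the order of the slabs, replace $g$ by $-g$, and exchange $E^+$ with $E^-$.
\end{proof}

Summing a configuration over the paths gives fluxes on the edges and leaks at the nodes, with
$$
\text{inflow}(z)-\text{outflow}(z)+E^+(z)-E^-(z)=g(z)m(z).
$$
Conversely, every non-negative solution of these equations comes from a configuration. To see this, decompose the flow into elementary flows from a source to a sink, extend each of them to a path, and assign the volume of the nodes with $g=0$ arbitrarily. So (a) and linear programming duality give a function $\chi$ on the nodes with $|\chi|\le\kappa$ and
\begin{equation}\label{E:dual}
\chi(z)-\chi(x)\le\gap(x,z)+\ve T(z)\qquad\text{for }x\in V_{i-1},\ z\in V_i,
\end{equation}
with equality on every edge carrying flux. In particular, \emph{along consecutive edges carrying flux the sum of the gaps is at most $2\kappa$.}

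\subsection{The demands are met}

\begin{lemma}\label{L:demand}
For fixed $\delta,j,g,\ve$, the configurations of Lemma \ref{L:equil} satisfy
$$
\lim_{\eta\to0}\ \sum_{\gamma,i}(D_i^\gamma-h_i^\gamma)_+=0 .
$$
\end{lemma}

\begin{proof}
Fix $0<i<L$. By (c), the sum over $\gamma$ equals $\mathcal E:=\sum_{z\in V_i}(D(z)-m(z))_+$.

\medskip
{\bf Step 1: potentials.} Put $\psi:=u+\chi$ and define two $1$-Lipschitz functions on $X$:
$$
\alpha:=\min_{x\in V_{i-1}}[\psi(x)+\sfd(x,\cdot)],\qquad
\beta:=\max_{y\in V_{i+1}}[\psi(y)-\ve T(y)-\sfd(\cdot,y)].
$$
By \eqref{E:dual}, $\beta\le\psi\le\alpha+\ve T$ on $V_i$. Suppose that $D_i^\gamma>0$, and write $(x,z,y)=(\gamma_{i-1},\gamma_i,\gamma_{i+1})$. Both edges carry flux. Hence $\beta(z)=\alpha(z)+\ve T(z)$, and $x$ and $y$ attain the extrema defining $\alpha(z)$ and $\beta(z)$. It follows that $\alpha(x)=\psi(x)$ and $\beta(y)=\psi(y)-\ve T(y)$, so
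\begin{equation}\label{E:triple}
\begin{aligned}
\alpha(z)&=\alpha(x)+\sfd(x,z),&\qquad|\alpha(x)-u(x)|&\le\kappa,\\
\beta(y)&=\beta(z)+\sfd(z,y),&\qquad|\beta(y)-u(y)|&\le2\kappa .
\end{aligned}
\end{equation}
The function $\tilde T:=(\beta-\alpha)_+/\ve$ is at most $T$ on $V_i$, and equals $T$ where $D>0$. By (b),
\begin{equation}\label{E:excess}
\mathcal E=\sum_{z\in V_i}\tilde T(z)^k\,(D(z)-m(z))\qquad\text{for every }k\ge1 .
\end{equation}

{\bf Step 2: the limit.} For each $\gamma$ with $D_i^\gamma>0$, scale down $(h_{i-1}^\gamma,h_{i+1}^\gamma)$ to a pair $(a,c)$ with $\M(a,c)=D_i^\gamma$. Place the mass $a+c$ at the point
$$
(x,z,y,s)=\big(\gamma_{i-1},\gamma_i,\gamma_{i+1},\tfrac c{a+c}\big).
$$
Every sequence $\eta\to0$ has a subsequence along which these measures converge weakly to a measure $\pi$, and $\alpha,\beta$ converge locally uniformly. We keep the names $\alpha,\beta$ for the limits. The measure $\pi$ satisfies \eqref{E:adm}, and \eqref{E:triple} holds on its support. Moreover $\beta-\alpha\le\ve$ on $\bar X_i$. Let $Z:=\{z\in\bar X_i:\beta(z)-\alpha(z)=\ve\}$. Passing to the limit in \eqref{E:excess}, and then letting $k\to\infty$, gives
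\begin{equation}\label{E:limexcess}
\lim\mathcal E=\int_{\{z\in Z\}}\M(1-s,s)\,d\pi-\mm(Z\cap X_i).
\end{equation}

{\bf Step 3: the set $Z$ cannot be avoided.} We may assume that $\pi':=\pi|_{\{z\in Z\}}$ is not zero. Let $A\subset\bar X_{i-1}$ and $B\subset\bar X_{i+1}$ be the projections of its support on the variables $x$ and $y$. Every geodesic from $A$ to $B$ meets $X_i$, where $\beta-\alpha\le\ve$. Therefore
$$
\beta(y)-\alpha(x)\le\sfd(x,y)+\ve\qquad\text{on }A\times B .
$$
By \eqref{E:triple}, equality holds on the support of $\pi'$. So the $1$-Lipschitz function $w:=\min_{x\in A}[\alpha(x)+\sfd(x,\cdot)]$ equals $\alpha$ on $A$ and $\beta-\ve$ on $B$, and $x\preceq_wy$ on the support of $\pi'$. We have $|w-u|\le3\kappa<\omega/J$ on $A\cup B$. Hence Proposition \ref{P:slab} applies to $w-r_i$, and gives $\int\M(1-s,s)\,d\pi'\le\mm(S)$.

Let $z\in S$, say $x\preceq_wz\preceq_wy$ with $x\in A$ and $y\in B$. Since $w-u$ is non-decreasing along $w$-rays, $|w(z)-u(z)|\le3\kappa$. Thus $|u(z)-r_i|<\omega$, and $z\in X_i$. Moreover
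$$
\beta(z)-\alpha(z)\ge\beta(y)-\sfd(z,y)-\alpha(x)-\sfd(x,z)=\ve .
$$
So $S\subset Z\cap X_i$, and \eqref{E:limexcess} gives $\lim\mathcal E\le0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:loc}}

Call a probability measure $\sum_{i=k}^{k'}h_i\delta_{z_i}$ a \emph{$\delta$-chain} if, for some $j$,
$$
z_i\in\bar X_i^j,\qquad \sum_{i=k+1}^{k'}\gap(z_{i-1},z_i)\le2\kappa,\qquad h_i\ge\M(h_{i-1},h_{i+1})\quad\text{for }k<i<k' .
$$

{\bf Step 1: the leaks are small.} Join the pairs of $\pi^j$ by geodesics. On each geodesic record the endpoints and the points at the levels $r_i$ of the intermediate slabs, and replace them by the nodes of their cells. This gives a flow along edges with gap at most $4\eta$. Complete it with leaks and use it as a competitor in (a). We get
$$
\limsup_{\eta\to0}E(\xi)\le\big\|g\mm|_{X^j}-(\pi_1^j-\pi_0^j)\big\|+\ve L\|\pi^j\|/\kappa .
$$
Choose $\ve$ so that the last term is at most $\delta/J$. By Lemma \ref{L:leak}, the sum over $j$ of the right sides tends to $0$ with $\delta$.

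\medskip
{\bf Step 2: the limit $\eta\to0$.} For each path, divide the vector of its volumes, fluxes and leaks by the sum of its entries, and give the path this sum as a weight. Paths with zero vector are omitted. A configuration thus becomes a measure on the product of $\prod_i\bar X_i$ with a fixed simplex. Its mass is bounded uniformly in $\eta$, by \eqref{E:config} and Step 1.

Take a weak limit. The limit volumes add up to $\mm|_{X^j}$, and the bound on the total leak persists. Almost every limit path satisfies the first equation in \eqref{E:config}, and has total gap at most $2\kappa$ along consecutive edges with positive flux. By Lemma \ref{L:demand} it also satisfies
$$
h_i\ge\min\{\M(h_{i-1},h_{i+1}),\,kF_i,\,kF_{i+1}\}\qquad\text{for all }k\ge1 .
$$
Cut each path at its edges with zero flux. Every piece with non-zero volume is a multiple of a $\delta$-chain, and on each piece $|\sum_ig(z_i)h_i|$ is at most the sum of its leaks. Summing over $j$, we obtain a finite measure $\qq_\delta$ on $\cP(X)$, concentrated on $\delta$-chains, with
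\begin{equation}\label{E:qdelta}
\int\vartheta\,\qq_\delta(d\vartheta)=\mm|_{Y_\delta},\qquad \lim_{\delta\to0}\int\Big|\int f\,d\vartheta\Big|\,\qq_\delta(d\vartheta)=0 .
\end{equation}

{\bf Step 3: limits of chains are needles.} Consider a weakly convergent sequence of $\delta$-chains with $\delta\to0$. For $i<i'$ we have $0\le\gap(z_i,z_{i'})\le2\kappa$, and $|u(z_i)-r_i|\le\omega$. By the Arzel\`a-Ascoli argument, along a subsequence the maps $r_i\mapsto z_i$ converge uniformly to a $u$-ray, parametrized by the values of $u$ on a compact interval $I$. If $I$ is a point, the limit is a Dirac mass.

Otherwise let $y_i:=(h_i/\max h)^p\in[0,1]$. By \eqref{E:M},
$$
y_{i-1}-2y_i+y_{i+1}\le2(b^{-p}-1)y_i=-\big(K/n+o(1)\big)\delta^2y_i .
$$
So $y_i-Cr_i^2$ is a concave sequence, for a constant $C$ independent of $\delta$. Along a further subsequence, the piecewise linear interpolants of $y_i$ converge locally uniformly in the interior of $I$. The limit $y$ satisfies $y''+\frac Kny\le0$ and extends continuously to $I$.

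The limit is not zero. Indeed, take a point where $y_i=1$ and a second point at a small fixed distance from it. By semiconcavity, $y_i\ge1/4$ on the middle third of the segment between them. By dominated convergence, the limit of the chains is therefore the needle with density proportional to $y^n$.

\medskip
{\bf Step 4: the limit $\delta\to0$.} The measures $\qq_\delta$ have bounded mass and live on the compact space $\cP(\{u\le U+1\})$. Let $\qq$ be a weak limit. Its barycenter is $\mm|_{\{u\le U\}}$. By Step 3, its support consists of needles carried by $u$-rays. For $f'\in C_c(X)$, \eqref{E:qdelta} gives $\int|\int f'd\vartheta|\,d\qq\le\|f-f'\|_{L^1}$. Hence $\int|\int f\,d\vartheta|\,d\qq\le2\|f-f'\|_{L^1}$, which is arbitrarily small. Finally, write $\mm|_{\{u>U\}}$ as an integral of Dirac masses; $f$ vanishes on this set. \qed

\section{Sharp Brunn-Minkowski inequality and the $\CD(K,N)$ condition}\label{S:CD}

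For $\gamma\in\Geo(X)$, $v_0,v_1\in[0,\infty]$ and $t\in(0,1)$ put
$$
\mathcal V_t:=\Big(\tau^{(1-t)}_{K,N}(\ell(\gamma))\,v_0^{1/N}+\tau^{(t)}_{K,N}(\ell(\gamma))\,v_1^{1/N}\Big)^N .
$$
This function is lower semicontinuous in $(t,\gamma,v_0,v_1)$.

\begin{theorem}\label{T:density}
For all $\mu_i=\varrho_i\mm\in\cP_2(X)$, $i=0,1$, there is $\nu\in\Opt(\mu_0,\mu_1)$ such that, with $v_i=1/\varrho_i(\gamma_i)$,
\begin{equation}\label{E:density}
(\ee_t)_\sharp(\mathcal V_t\,\nu)\le\mm\qquad\text{for every }t\in(0,1).
\end{equation}
\end{theorem}

If $N<2$, then $X$ is an essentially non-branching $\CD^*(K,N)$ space by Section \ref{Ss:low}. It then satisfies $\CD(K,N)$ in the pointwise form $\varrho_t(\gamma_t)\mathcal V_t\le1$ \cite{CMi,Li}, which implies \eqref{E:density}. So let $N\ge2$.

We may assume that $\varrho_0,\varrho_1$ are bounded and have compact supports $S_0,S_1$. Indeed, in general we truncate and renormalize them, and take a weak limit of the joint laws of $(\gamma,v_0,v_1)$. In the limit, $(\gamma_i,v_i)$ has law $({\rm id},1/\varrho_i)_\sharp\mu_i$, and \eqref{E:density} persists by lower semicontinuity.

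\subsection{Level sets of the Kantorovich potential}

The material of this subsection is adapted from \cite[Part I]{CMi}. By Kantorovich duality there is a continuous function $\f_0$ on $S_0$ with the following property. Let
\begin{gather*}
\f_t(x):=\min_{y\in S_0}\Big[\f_0(y)+\frac{\sfd(y,x)^2}{2t}\Big],\\
\Gamma:=\{\gamma\in\Geo(X):\gamma_0\in S_0,\ \gamma_1\in S_1,\ \f_1(\gamma_1)=\f_0(\gamma_0)+\ell(\gamma)^2/2\}.
\end{gather*}
Then a dynamical plan from $\mu_0$ to $\mu_1$ is optimal if and only if it lives on the compact set $\Gamma$. For $t<t'$ we have
\begin{equation}\label{E:HL}
\f_{t'}(y)\le\f_t(x)+\frac{\sfd(x,y)^2}{2(t'-t)},
\end{equation}
with equality along the geodesics of $\Gamma$. Conversely, consider a curve from $S_0$ to $S_1$ made of constant speed geodesic pieces. If \eqref{E:HL} is an equality on each piece, then the curve belongs to $\Gamma$, by the Cauchy-Schwarz inequality. In particular, two elements of $\Gamma$ which meet at a time $t\in(0,1)$ have the same length.

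Fix $s\in(0,1/4)$ and let
$$
G:=\{(t,\gamma_t):\ \gamma\in\Gamma,\ \ell(\gamma)>0,\ s<t\le1-s+s^2\}.
$$
On $G$ the following functions are well defined and continuous:
$$
\ell(t,\gamma_t):=\ell(\gamma),\qquad \Phi(t,\gamma_t):=\f_s(\gamma_s)=\f_t(\gamma_t)-(t-s)\ell(\gamma)^2/2 .
$$
Let $u_a$ be the distance from the compact set $\{\f_s\le a\}$. If $\Phi(t,x)=a$, then \eqref{E:HL} shows that $u_a(x)=(t-s)\ell(t,x)$.

\begin{lemma}\label{L:slice}
Let $(t,x),(t',y)\in G$ satisfy $\Phi(t,x)=\Phi(t',y)=a$ and $x\preceq_{u_a}y$. Then $\ell(t,x)=\ell(t',y)$. Moreover, every geodesic from $x$ to $y$ is the restriction to $[t,t']$ of some $\gamma\in\Gamma$ with $\f_s(\gamma_s)=a$. In particular the map $\Psi(t,x):=(\Phi(t,x),x)$ is injective on $G$.
\end{lemma}

\begin{proof}
Take $\gamma',\gamma''\in\Gamma$ with $\gamma'_t=x$ and $\gamma''_{t'}=y$. Then
$$
\sfd(\gamma'_s,x)+\sfd(x,y)=u_a(y)\le\sfd(\gamma'_s,y),\qquad u_a(y)=(t'-s)\ell(\gamma'').
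$$
Follow $\gamma'$ on $[0,s]$. On $[s,t']$ go from $\gamma'_s$ through $x$ to $y$, at speed $\ell(\gamma'')$. On $[t',1]$ follow $\gamma''$. Equality holds in \eqref{E:HL} on the three pieces, so this curve is in $\Gamma$. Thus $\ell(\gamma')=\ell(\gamma'')$, and the curve reaches $x$ at time $t$. Injectivity is the case $x=y$.
\end{proof}

For fixed $x$, $\f_t(x)$ is a concave function of $1/t$. So for a.e.\ $t$ its one-sided derivatives in $t$ are differentiable, and it has a second order Taylor expansion. Let $G'\subset G$ be the Borel set where this happens. Then $G\setminus G'$ is $dt\otimes\mm$-negligible. On $G'$ put
$$
\lambda(t,x):=1-(t-s)\,\partial_t^2\f_t(x)/\ell(t,x)^2 .
$$

\begin{lemma}\label{L:jac}
We have $\lambda(t,x)\ge s/t$ on $G'$, and
\begin{equation}\label{E:cov}
\Psi_\sharp\big(\ell^2\lambda\,(dt\otimes\mm)|_G\big)=(da\otimes\mm)|_{\Psi(G)} .
\end{equation}
If $\gamma\in\Gamma$, $t<t'$ and $(t,\gamma_t),(t',\gamma_{t'})\in G'$, then
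\begin{equation}\label{E:third}
\frac1{\lambda(t,\gamma_t)}\ge1-\theta+\frac\theta{\lambda(t',\gamma_{t'})},\qquad\theta:=\frac{t-s}{t'-s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $x=\gamma_t$ with $\gamma\in\Gamma$ of length $\ell$. For $r\in(0,1)$, \eqref{E:HL} gives
$$
\f_1(\gamma_1)-\frac{(1-t)^2\ell^2}{2(1-r)}\le\f_r(x)\le\f_0(\gamma_0)+\frac{t^2\ell^2}{2r},
$$
with equalities at $r=t$. Hence $\partial_t\f_t(x)=-\ell^2/2$ on $G$, and $\partial_t^2\f_t(x)\le\ell^2/t$ on $G'$. The latter means $\lambda\ge s/t$.

Write these bounds for two times of $G_x:=\{t:(t,x)\in G\}$, evaluate each at the other time, and add. This shows that $t\,\ell(t,x)$ is non-decreasing and $(1-t)\ell(t,x)$ is non-increasing on $G_x$. So $\ell(\cdot,x)$ and $\Phi(\cdot,x)$ are Lipschitz on $G_x$. Since $\Phi=\f_t+(t-s)\partial_t\f_t$, the derivative of $\Phi(\cdot,x)$ is $-\ell^2\lambda$ a.e.\ on $G_x$. As $\Phi(\cdot,x)$ is injective, the area formula and Fubini's theorem give \eqref{E:cov}.

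For \eqref{E:third}, write $\lambda,\lambda'$ for the two values. Apply \eqref{E:HL} to the points $\gamma_t,\gamma_{t'}$ at the times $t+\ve\theta$ and $t'+\ve k$, where $k\in\R$. The terms of order $0$ and $1$ in $\ve$ cancel. The terms of order $2$ give
$$
(1-\lambda')k^2\le(1-\lambda)\theta+\frac{(k-\theta)^2}{1-\theta},\qquad\text{that is}\qquad
\lambda\le\frac{\lambda'k^2}\theta+\frac{(1-k)^2}{1-\theta}.
$$
Minimizing over $k$ yields \eqref{E:third}.
\end{proof}

\subsection{Proof of Theorem \ref{T:density}}

{\bf Step 1: an auxiliary plan.} Let $\bar\mu_t=\bar\varrho_t\mm$ be the geodesic provided by $\CD^*(K,N)$ or by $\CD^e(K,N)$, and let $\bar\nu\in\Opt(\mu_0,\mu_1)$ be a lift of it. Let $t\to i\in\{0,1\}$. In the first case $\liminf H(\bar\mu_t)\ge H(\mu_i)$, with $H$ as in Lemma \ref{L:supp}. In the second case $\limsup\Ent(\bar\mu_t)\le\Ent(\mu_i)$. Also $\bar\mu_t\to\mu_i$ weakly. By the equality case of Jensen's inequality, every Young measure generated by $\bar\varrho_t$ is then the Dirac mass at $\varrho_i$. So $\bar\varrho_t\to\varrho_i$ in measure, and therefore
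\begin{equation}\label{E:L1}
\bar\varrho_t\to\varrho_i\quad\text{in }L^1(\mm)\quad\text{as }t\to i .
\end{equation}

Let $I_0:=(s,s+s^2]$ and $I_1:=(1-s,1-s+s^2]$. Choose $\gamma$ with law $\bar\nu$ and, independently, $t_i$ uniformly in $I_i$. On the event $\ell(\gamma)>0$, the pair $(t_i,\gamma_{t_i})$ has law $s^{-2}1_{I_i}\bar\varrho_t\,(dt\otimes\mm)|_G$, because the constant geodesics of $\Gamma$ do not meet $G$. By \eqref{E:cov}, the image of this law under $\Psi$ is $f_i^a(x)\,da\otimes\mm$, where
$$
f_i^a(x):=\frac{1_{I_i}(t)\,\bar\varrho_t(x)}{s^2\,\ell(t,x)^2\lambda(t,x)}\qquad\text{if }(a,x)=\Psi(t,x),\ (t,x)\in G',
$$
and $f_i^a(x):=0$ otherwise. Note that $f_0^af_1^a=0$. Disintegrating with respect to $a=\f_s(\gamma_s)$ shows that $f_0^a\mm\preceq_{u_a}f_1^a\mm$ for a.e.\ $a$.

\medskip
{\bf Step 2: a new plan.} Apply Theorem \ref{T:loc} to $f_1^a-f_0^a$ and $u_a$, and write the result as $\mm=\int\vartheta\,\qq_a(d\vartheta)$. The needles which matter lie in a fixed compact set, and the conditions on them are Borel in $(a,\qq_a)$. So $\qq_a$ can be chosen measurably in $a$, by von Neumann's selection theorem. Let
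$$
P:=\int f_0^a\,d\vartheta=\int f_1^a\,d\vartheta .
$$
Choose $(a,\vartheta)$ according to the measure $P\,\qq_a(d\vartheta)\,da$. Given $(a,\vartheta)$, choose $x_0,x_1$ independently, with laws $f_i^a\vartheta/P$. Define new times by $\Psi(t_i,x_i)=(a,x_i)$. Then $(t_i,x_i)$ has the same law as $(t_i,\gamma_{t_i})$ had in Step 1 on the event $\ell>0$.

By Lemma \ref{L:slice}, $\ell:=\ell(t_0,x_0)=\ell(t_1,x_1)$ depends only on $(a,\vartheta)$, and $x_0\preceq_{u_a}x_1$. By the same lemma we can choose, measurably, a geodesic $\gamma\in\Gamma$ with $\f_s(\gamma_s)=a$ which runs along the needle from $x_0$ to $x_1$ during $[t_0,t_1]$. Put
$$
v_i:=1/\bar\varrho_{t_i}(x_i),\qquad\lambda_i:=\lambda(t_i,x_i).
$$
We write $\E$ for the integral with respect to this joint law, whose total mass is $\bar\nu(\{\ell>0\})$.

\medskip
{\bf Step 3: the estimate on one needle.} Fix $(a,\vartheta)$ with $P>0$. Then $\vartheta$ is not a Dirac mass; let $h$ be its density. The part of the needle where $f_i^a>0$ has length at most $s^2\ell$. Therefore
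$$
P\,\E[v_i\lambda_i\mid a,\vartheta]=\frac{\vartheta(\{f_i^a>0\})}{s^2\ell^2}\le\frac1\ell\,\operatorname*{ess\,sup}_{\{f_i^a>0\}}h .
$$
Let $t\in I:=(s+s^2,1-s)$. The point $\gamma_t$ is the point of the needle where $u_a=(t-s)\ell$. Let $\varsigma_0$ and $\varsigma_1$ be the infima, over $(r_0,r_1)\in I_0\times I_1$, of
$$
\sigma_{K,n}^{(\frac{r_1-t}{r_1-r_0})}\big((r_1-r_0)\ell\big)\qquad\text{and}\qquad\sigma_{K,n}^{(\frac{t-r_0}{r_1-r_0})}\big((r_1-r_0)\ell\big).
$$
Put
$$
Y_t:=\big(\varsigma_0(v_0\lambda_0)^{1/n}+\varsigma_1(v_1\lambda_1)^{1/n}\big)^n>0 .
$$
Since $n\ge1$, this is a concave function of $(v_0\lambda_0,v_1\lambda_1)$. So \eqref{E:conc} and Jensen's inequality give $h(\gamma_t)\ge\ell P\,\E[Y_t\mid a,\vartheta]$. For every Borel function $g\ge0$ it follows that
$$
\int g(a,x)\,\vartheta(dx)\ge\int_Ig(a,\gamma_t)h(\gamma_t)\,\ell\,dt\ge P\,\E\Big[\int_Ig(a,\gamma_t)\,\ell^2Y_t\,dt\ \Big|\ a,\vartheta\Big].
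$$

{\bf Step 4: return to fixed times.} Integrate the last inequality with respect to $\qq_a(d\vartheta)\,da$. Since $(a,\gamma_t)=\Psi(t,\gamma_t)$, formula \eqref{E:cov} gives
$$
\E\int_Ig(t,\gamma_t)\,\ell^2Y_t\,dt\le\int_Gg\,\ell^2\lambda\,dt\,d\mm
$$
for every Borel function $g\ge0$ on $G$. In particular $(t,\gamma_t)\in G'$ almost everywhere. Replacing $g$ by $g/(\ell^2\lambda)$, we find that for a.e.\ $t\in I$
$$
\E\big[g(\gamma_t)\,Y_t/\lambda(t,\gamma_t)\big]\le\int_{\{x:\,(t,x)\in G\}}g\,d\mm\qquad\text{for all non-negative }g\in C_c(X).
$$
By \eqref{E:third} with $t'=t_1$ and by H\"older's inequality, $Y_t/\lambda(t,\gamma_t)$ is at least
$$
\mathcal V_t^s:=\Big((1-\theta)^{\frac1N}\varsigma_0^{\frac nN}\Big(\frac{v_0}{1+s}\Big)^{\frac1N}+\theta^{\frac1N}\varsigma_1^{\frac nN}v_1^{\frac1N}\Big)^N,\qquad\theta=\frac{t-s}{t_1-s}.
$$
Here we used $\lambda_0\ge s/t_0\ge1/(1+s)$. The factor $\lambda_1$ has cancelled.

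Now add back the constant geodesics of $\bar\nu$. For them take $t_i$ as in Step 1, $v_i:=1/\bar\varrho_{t_i}(\gamma_{t_i})$ and $\mathcal V_t^s:=\mathcal V_t$. Their marginal $\varrho^*\mm$ does not depend on time and is bounded by every $\bar\mu_t$. So $\mathcal V_t\le\max\{v_0,v_1\}\le1/\varrho^*$ for them. They also stay outside $G$. We have thus built a probability measure $\nu^s$ on triples $(\gamma,v_0,v_1)\in\Gamma\times[0,\infty]^2$ with
$$
(\ee_t)_\sharp(\mathcal V_t^s\,\nu^s)\le\mm\qquad\text{for a.e. }t\in I .
$$
In this formula $\mathcal V^s_t$ is replaced by its infimum over $t_1\in I_1$, so that it depends only on the triple.

\medskip
{\bf Step 5: the limit $s\to0$.} Take a weak limit of $\nu^s$ along a sequence $s\to0$. We have $\sfd(\gamma_i,\gamma_{t_i})=O(s)$. So by \eqref{E:L1} the limit law of $(\gamma_i,v_i)$ is $({\rm id},1/\varrho_i)_\sharp\mu_i$. Hence the limit law $\nu$ of $\gamma$ belongs to $\Opt(\mu_0,\mu_1)$, and $v_i=1/\varrho_i(\gamma_i)$ almost surely. Along every convergent sequence of triples, $\liminf\mathcal V_t^s\ge\mathcal V_t$. This gives \eqref{E:density} for a.e.\ $t$. Testing against continuous functions and using Fatou's lemma gives it for every $t\in(0,1)$. \qed

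\subsection{Proof of Theorem \ref{T:introCD}}

Assume $\CD^*(K,N)$ or $\CD^e(K,N)$, and let $\nu$ be given by Theorem \ref{T:density}. Since $\mathcal V_t>0$, the measure $\mu_t:=(\ee_t)_\sharp\nu$ has a density $\varrho_t$. Inequality \eqref{E:density} says that
$$
1/\varrho_t(\gamma_t)\ge\E_\nu[\mathcal V_t\mid\gamma_t].
$$
By Jensen's inequality, $\int\varrho_t^{1-1/N'}d\mm\ge\int\mathcal V_t^{1/N'}d\nu$ for $N'\ge N$. H\"older's inequality and \eqref{E:coeff} give
$$
\mathcal V_t^{1/N'}=\mathcal V_t^{1/N'}\big((1-t)+t\big)^{1-N/N'}\ge\tau^{(1-t)}_{K,N'}(\ell)\,v_0^{1/N'}+\tau^{(t)}_{K,N'}(\ell)\,v_1^{1/N'}.
$$
This proves $\CD(K,N)$, and hence $\CD^*(K,N)$. In the same way,
$$
-\frac1N\Ent(\mu_t)\ge\int\log\mathcal V_t^{1/N}d\nu\ge\int\log\Big(\sigma^{(1-t)}_{K,N}(\ell)\,v_0^{1/N}+\sigma^{(t)}_{K,N}(\ell)\,v_1^{1/N}\Big)d\nu .
$$
The last integrand is a convex function of $(\log v_0,\log v_1,\ell^2)$, by \cite[Lemma 2.11]{EKS}. So Jensen's inequality gives $\CD^e(K,N)$.

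For \eqref{E:BM} it suffices, by exhaustion, to consider bounded sets. Let $\mu_i$ be the uniform probability measure on $A_i$. Then $v_i=\mm(A_i)$, and \eqref{E:density} gives $\mm(A_t)\ge\int\mathcal V_t\,d\nu$. The monotonicity of $\tau$ in the length concludes the proof. \qed

\section{Sharp functional and isoperimetric inequalities}\label{S:ineq}

\begin{proof}[Proof of Theorem \ref{T:introineq}]
The deductions are those of \cite{CM1,CM2}. We recall them to show that only \eqref{E:loc} is used. Since $\mm(X)=1$, the measure $\qq$ is a probability measure. Every needle has length at most $D$, and the derivative of $f$ along a needle is bounded by $|\nabla f|$.

For (i), apply Theorem \ref{T:introloc} to $f|f|^{p-2}$. For a.e.\ $q$ we get
$$
\lambda^{1,p}_{K,N,D}\int|f|^pd\mm_q\le\int|\nabla f|^pd\mm_q .
$$
If $\mm_q$ is a Dirac mass this holds because $f$ vanishes at that point. Otherwise it holds by the definition of the constant. Now integrate in $q$.

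For (ii), apply the theorem to $f-1$. Then $\int f\,d\mm_q=1$, so the inequality holds for $\mm_q$; on a Dirac mass its left side is zero. Integrate in $q$. Statement (iii) follows from (ii), because on any metric measure space a log-Sobolev inequality with constant $\alpha$ implies the Talagrand inequality with constant $2/\alpha$ \cite{GL}.

For (iv), apply the theorem to $|f|^p-\int|f|^pd\mm$. Then $\int|f|^pd\mm_q=\int|f|^pd\mm$ for a.e.\ $q$. So the only non-linear term in the inequality for $\mm_q$ does not depend on $q$, and we can integrate.

For (v), let $v:=\mm(A)\in(0,1)$ and apply the theorem to $1_A-v$. Then $\mm_q(A)=v$, so $\mm_q$ is not a Dirac mass. The $\ve$-neighbourhood $A^\ve$ of $A$ contains the $\ve$-neighbourhood of $A\cap\supp\mm_q$ inside the needle. By Fatou's lemma,
\[
\mm^+(A)=\liminf_{\ve\downarrow0}\int_Q\frac{\mm_q(A^\ve)-\mm_q(A)}\ve\,\qq(dq)\ge\mathcal I_{K,N,D}(v).\qedhere
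\]
\end{proof}

\begin{remark}
The constants in (i), (ii), (iv) and (v) are sharp, because the one-dimensional spaces which define them satisfy $\CD^*(K,N)$. The constant in (iii) is the one obtained in \cite{CM2}; it is sharp when $K>0$ and $D=\pi\sqrt{(N-1)/K}$. Dividing (v) by $\mm(A)$ gives the sharp bound on the Cheeger constant, which is the case $p=1$ of (i); see \cite[Section 5]{CM2}.
\end{remark}

\end{document}
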